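\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cee}{{\mathbb C}}
\newcommand{\Ree}{{\mathbb R}}
\newcommand{\Zee}{{\mathbb Z}}
\newcommand{\En}{{\mathbb N}}
\newcommand{\fH}{{\mathcal H}}
\newcommand{\fK}{{\mathcal K}}
\newcommand{\fU}{{\mathcal U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
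\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Convolution powers and strong convergence]
{Convolution powers, discontinuous vectors and strong convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an adapted, strictly aperiodic probability measure on a locally
compact group $G$, and $\pi$ a continuous unitary representation. We settle the
question of whether the powers $\pi(\mu)^n$ must converge strongly. They do for
every such measure on a Lie group. They do on every locally compact group if
$\mu$ has compact support, or merely a finite second moment on $G/G^\circ$. In
general they do not, even for a measure of full support.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some classical limit theorems}
Let $G$ be a locally compact group and $\mu$ a Radon probability measure on $G$.
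We call $\mu$ {\it adapted} if its support generates a dense subgroup, and
{\it strictly aperiodic} if its support lies in no coset of a proper closed
normal subgroup. For a continuous unitary representation $\pi$ of $G$ on $\fH$,
let $\pi(\mu)=\int_G\pi(g)\,d\mu(g)$, and let $P_\pi$ be the projection onto the
invariant vectors. If $\mu$ is adapted, the Ces\`aro means of the powers
$\pi(\mu)^n$ converge strongly to $P_\pi$, by the mean ergodic theorem. One
would like to dispense with the averaging, and have
\begin{equation}\label{eq:strong}
\lim_{n\to\infty}\norm{\pi(\mu)^n\eta-P_\pi\eta}=0\quad\text{for all }\eta\text{ in }\fH.
\end{equation}

If $\mu$ is adapted and carried by a coset of a proper closed normal subgroup
$N$, then $G/N$ is abelian, and its non-trivial characters violate
(\ref{eq:strong}). Hence strict aperiodicity is necessary. For compact groups it
is sufficient, by the theorem of Kawada and It\^o \cite{ki}. The general problem
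was studied by Derriennic and Lin \cite{dl}, by Jones, Rosenblatt and Tempelman
\cite{jrt}, and by Lin and Wittmann \cite{lw94,lw95}. For adapted, strictly
aperiodic $\mu$, these works give weak convergence in all cases. They give
(\ref{eq:strong}) under extra hypotheses, for example that $\mu$ is spread out,
or that $G$ is nilpotent or has small invariant neighbourhoods. For the regular
representation of a non-compact group, (\ref{eq:strong}) amounts to the decay of
concentration functions, due to Jaworski, Rosenblatt and Willis \cite{jrw}. To
our knowledge it has remained open whether (\ref{eq:strong}) always holds, even
for Lie groups, and even for finitely supported measures.

\subsection{Plan}
Let $\mu$ be adapted and strictly aperiodic, and let $G^\circ$ denote the
identity component. Our main result, Theorem \ref{theo:main}, is that
(\ref{eq:strong}) holds for every $\pi$ in each of the following cases:

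$\bullet$ $G/G^\circ$ is discrete;

$\bullet$ $G/G^\circ$ is compactly generated, and $\mu$ has finite second moment
for its word length.

\noindent This covers all Lie groups and all almost connected groups, with no
further condition on $\mu$. It also covers compactly supported measures on all
locally compact groups. Our second result, Theorem \ref{theo:counter}, shows that
the unrestricted problem has a negative answer.

A related point of view appears in Spronk \cite{spronk}. There the splitting of a
representation into return and flight vectors is one of a family of splittings,
indexed by group topologies $\tau$ and implemented by central idempotents. One
summand consists of the $\tau$-continuous vectors, and the other of vectors which
are very far from being so. Our splittings resemble Hilbert space cases of this, and are
elementary, but we apply them to a discontinuous representation: the ultrapower
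of $\pi$, in which the orbit $(\pi(\mu)^n\eta)_n$ becomes a single {\it tail}
vector.

In Section \ref{sec:tails} we see that the tail is purely discontinuous for the
topology of $G$, and is a flight vector. In Section \ref{sec:profinite} we show
that a moment condition forces it to be almost periodic for a profinite subgroup,
and hence to be zero. The tool is a gauge of almost periodicity which, under the
action of $G$, changes only to second order. In Section \ref{sec:connected} we
deal with $G^\circ$, using the splittings attached to normal subgroups, together
with theorems of Moore \cite{moore} and of \cite{jrw}. We close with the
counterexample.

\section{Tails and discontinuous vectors}\label{sec:tails}

\subsection{Conventions}
Until Section \ref{sec:counter}, $\mu$ is adapted and strictly aperiodic. Both
properties pass to the image of $\mu$ under a continuous homomorphism with dense
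range. We write $g\xi$ for $\pi(g)\xi$, and $T=\pi(\mu)$.

Since $P_\pi$ commutes with $\pi(G)$, it suffices to consider representations
without non-zero invariant vectors, and {\it we assume this of $\pi$}. We say
that $\pi$ is {\it stable} if $T^n\to0$ strongly. The vectors $\eta$ for which
$T^n\eta\to0$ form a closed subspace. Hence $\pi$ is stable if its stable
subrepresentations span a dense subspace.

For $\xi$ in $\fH$ and $j\geq1$, expanding the square gives
\begin{equation}\label{eq:variance}
\int_G\norm{g\xi-T^j\xi}^2\,d\mu^{*j}(g)=\norm{\xi}^2-\norm{T^j\xi}^2.
\end{equation}
Suppose that $T\xi=\lambda\xi$, where $\xi\neq0$ and $|\lambda|=1$. Then
$g\xi=\lambda\xi$ on $\supp\mu$, by (\ref{eq:variance}). Thus $G$ acts on
$\Cee\xi$ by a character which is constant on $\supp\mu$. This character is
trivial by strict aperiodicity, contrary to our assumption on $\pi$. Hence the
mean ergodic theorem provides
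\begin{equation}\label{eq:met}
\lim_{J\to\infty}\Bigl\|\frac1J\sum_{j=0}^{J-1}\lambda^{-j}T^j\eta\Bigr\|=0
\quad\text{for }\eta\text{ in }\fH\text{ and }|\lambda|=1.
\end{equation}

\subsection{The asymptotic stabilizer}
Fix a unit vector $\eta$, and put $\eta_n=T^n\eta$. We let
\begin{align*}
S_\eta&=\Bigl\{s\in G:\sum_n\norm{s\eta_n-\eta_{n+1}}^2<\infty\Bigr\},\\
K_\eta&=\Bigl\{k\in G:\sum_n\norm{k\eta_n-\eta_n}^2<\infty\Bigr\}.
\end{align*}

\begin{lemma}\label{lem:dense}
$K_\eta$ is a dense subgroup of $G$, and $S_\eta$ is a coset of $K_\eta$.
\end{lemma}

\begin{proof}
The triangle inequality shows that $K_\eta$ is a subgroup. By
(\ref{eq:variance}),
\[
\int_G\sum_n\norm{s\eta_n-\eta_{n+1}}^2\,d\mu(s)
=\sum_n\bigl(\norm{\eta_n}^2-\norm{\eta_{n+1}}^2\bigr)\leq1,
\]
so $\mu(S_\eta)=1$. Let $s\in S_\eta$. Up to square summable errors, $s$ carries
$\eta_n$ to $\eta_{n+1}$, and $s^{-1}$ carries it back. It follows that
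$S_\eta=sK_\eta=K_\eta s$. The normalizer of $\overline{K_\eta}$ is thus a closed
subgroup containing $S_\eta$, hence containing $\supp\mu$, so it is $G$. Since
$\supp\mu\subseteq s\overline{K_\eta}$, strict aperiodicity gives
$\overline{K_\eta}=G$.
\end{proof}

\subsection{Decomposition of the tail}
Fix a free ultrafilter $\fU$ on $\En$. The group $G$ acts unitarily, though in
general not continuously, on the ultrapower $\fH^\fU$. The vectors with
continuous orbit map form a closed invariant subspace $\fH^\fU_c$. The splitting
$\fH^\fU=\fH^\fU_c\oplus(\fH^\fU_c)^\perp$ is the one attached to the topology of
$G$ in \cite[Theo.\ 3.4, Cor.\ 3.6]{spronk}; see also \cite{dlg}. The {\it tail}
of $\eta$ is the vector $\tilde\eta=(\eta_n)_n$ in $\fH^\fU$. Its norm is
$\lim_n\norm{\eta_n}$, and
\begin{equation}\label{eq:shift}
k\tilde\eta=\tilde\eta\quad(k\in K_\eta),\qquad
s^j\tilde\eta=(\eta_{n+j})_n\quad(s\in S_\eta,\ j\geq0).
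\end{equation}

\begin{proposition}\label{prop:tail}
{\bf (i)} The tail $\tilde\eta$ is orthogonal to $\fH^\fU_c$.

{\bf (ii)} For $s$ in $S_\eta$, the numbers
\[
w_J=\Bigl(\frac1{J^2}\sum_{i,j=0}^{J-1}
\bigl|\ip{s^i\tilde\eta}{s^j\tilde\eta}\bigr|^2\Bigr)^{1/2}
\]
do not depend on $s$, and tend to $0$ as $J\to\infty$.
\end{proposition}

\begin{proof}
Let $s\in S_\eta$. Since $T$ is a contraction, (\ref{eq:met}) and
(\ref{eq:shift}) show that
\begin{equation}\label{eq:noatoms}
\lim_{J\to\infty}\frac1J\sum_{j=0}^{J-1}\lambda^{-j}s^j\tilde\eta=0
\quad\text{whenever }|\lambda|=1.
\end{equation}

(i) The projection $Q$ onto $\fH^\fU_c$ commutes with $G$. Thus $Q\tilde\eta$ is
a continuous vector fixed by the dense subgroup $K_\eta$, and so it is fixed by
$s$. Applying $Q$ to (\ref{eq:noatoms}), with $\lambda=1$, gives
$Q\tilde\eta=0$.

(ii) Independence of $s$ follows from (\ref{eq:shift}). By (\ref{eq:noatoms}),
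the spectral measure of $\tilde\eta$ for the unitary $s$ has no atoms. Hence
$w_J\to0$ by Wiener's lemma.
\end{proof}

\begin{corollary}\label{cor:normcont}
If $\pi$ is norm continuous, in particular if $G$ is discrete, then $\pi$ is
stable.
\end{corollary}

\begin{proof}
In this case $\fH^\fU_c=\fH^\fU$, so every tail is zero.
\end{proof}

\section{Profinite subgroups and almost periodicity}\label{sec:profinite}

\subsection{A gauge of almost periodicity}
We write $\norm{\cdot}_2$ for the Hilbert-Schmidt norm. Fix $t>0$. For a positive
trace class operator $\rho$ on $\fH$ we let
\[
\Psi(\rho)=\tr\bigl(t\rho(t+\rho)^{-1}\bigr).
\]
Roughly, this is the part of the trace carried by eigenvalues smaller than $t$.
We suppress $t$ from the notation, but it is essential that {\it all constants
and finite sets in the estimates below are independent of $t$}.

The function $\Psi$ is invariant under unitary conjugation. For fixed $\rho$,
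dominated convergence shows that $\Psi(\rho)\to0$ as $t\to0$. Completing the
square gives
\begin{equation}\label{eq:varPsi}
\Psi(\rho)=\min_A\Bigl\{\tr\bigl((I-A)\rho(I-A)^*\bigr)+t\norm{A}_2^2\Bigr\},
\end{equation}
where $A$ ranges over Hilbert-Schmidt operators. The minimum is attained at
$A=\rho(t+\rho)^{-1}$, which satisfies $0\leq A\leq I$.

\begin{lemma}\label{lem:convex}
Let $\fK$ be a Hilbert space.

{\bf (i)} The function $X\mapsto\Psi(XX^*)+\norm{X}_2^2$ is convex on the space
of Hilbert-Schmidt operators from $\fK$ to $\fH$.

{\bf (ii)} For such operators $X_1,\dots,X_m$ and $Y$ we have
\[
\Psi\Bigl(\frac1m\sum_iX_iX_i^*\Bigr)\leq
\frac1m\sum_i\Psi(X_iX_i^*)+\frac2m\sum_i\norm{X_i-Y}_2^2.
\]
\end{lemma}

\begin{proof}
(i) The function in question is $\sum_if(\sigma_i(X))$, where the $\sigma_i(X)$
are the singular values in decreasing order, and $f(x)=tx^2/(t+x^2)+x^2$. We have
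\[
f''(x)=\frac{2t^2(t-3x^2)}{(t+x^2)^3}+2\geq\frac32,
\]
so $f$ is convex and increasing on $[0,\infty)$, with $f(0)=0$. By Ky Fan's
inequalities, the sequence $\sigma_i(X+X')$ is weakly majorized by
$\sigma_i(X)+\sigma_i(X')$. Weak majorization is preserved by convex increasing
functions (see \cite[Ch.\ 1]{simon}), and (i) follows.

(ii) Let $\bar X$ be the mean of the $X_i$, and put
\[
v=\frac1m\sum_i\norm{X_i-\bar X}_2^2
=\frac1m\sum_i\norm{X_i}_2^2-\norm{\bar X}_2^2
\leq\frac1m\sum_i\norm{X_i-Y}_2^2.
\]
The operator $\frac1m\sum_iX_iX_i^*-\bar X\bar X^*$ is positive, with trace $v$.
Using the minimizer for $\bar X\bar X^*$ in (\ref{eq:varPsi}), we get
$\Psi(\frac1m\sum_iX_iX_i^*)\leq\Psi(\bar X\bar X^*)+v$. By (i),
$\Psi(\bar X\bar X^*)\leq\frac1m\sum_i\Psi(X_iX_i^*)+v$.
\end{proof}

Now let $V$ be a compact subgroup of $G$, with normalized Haar measure. For $\xi$
in $\fH$, define $X_V(\xi):L^2(V)\to\fH$ by
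$X_V(\xi)f=\int_Vf(v)v\xi\,dv$. This operator is linear in $\xi$, and
$\norm{X_V(\xi)}_2=\norm{\xi}$. We let
\[
\rho_V(\xi)=X_V(\xi)X_V(\xi)^*=\int_V\ip{\cdot}{v\xi}v\xi\,dv
\quad\text{and}\quad\Phi_V(\xi)=\Psi(\rho_V(\xi)).
\]
Since $\rho_V(\xi)$ commutes with $\pi(V)$, so does the minimizer in
(\ref{eq:varPsi}). Hence
\begin{equation}\label{eq:varPhi}
\Phi_V(\xi)=\min\bigl\{\norm{\xi-A\xi}^2+t\norm{A}_2^2:
A\text{ commutes with }\pi(V)\bigr\}.
\end{equation}
Thus, if $\Phi_V(\xi)$ is small, then $\xi$ is near a $V$-invariant subspace
whose dimension is bounded in terms of $t$. We read off from (\ref{eq:varPhi})
that
\begin{equation}\label{eq:mono}
\Phi_V\leq\Phi_W\text{ if }V\subseteq W,\quad\text{and}\quad
\Phi_V(g\xi)=\Phi_{g^{-1}Vg}(\xi).
\end{equation}

\begin{lemma}\label{lem:taylor}
{\bf (i)} For each $\xi$ there is a vector $\nabla$ such that
\[
\bigl|\Phi_V(\xi+\zeta)-\Phi_V(\xi)-\re\ip{\nabla}{\zeta}\bigr|\leq3\norm{\zeta}^2
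\quad\text{for all }\zeta\text{ in }\fH.
\]

{\bf (ii)} $\Phi_V(T\xi)\leq\int_G\Phi_V(g\xi)\,d\mu(g)+\norm{\xi}^2-\norm{T\xi}^2$.
\end{lemma}

\begin{proof}
(i) Let $A$ be the minimizer for $\xi$, and $\nabla=2(I-A)^2\xi$. Testing
(\ref{eq:varPhi}) with $A$ gives
\[
\Phi_V(\xi\pm\zeta)\leq\Phi_V(\xi)\pm\re\ip{\nabla}{\zeta}+\norm{\zeta}^2.
\]
By Lemma \ref{lem:convex} (i), $\Phi_V+\norm{\cdot}^2$ is convex, so
$\Phi_V(\xi+\zeta)+\Phi_V(\xi-\zeta)\geq2\Phi_V(\xi)-2\norm{\zeta}^2$. These
inequalities together give (i).

(ii) The convex function $\Phi_V+\norm{\cdot}^2$ is continuous by (i), so
Jensen's inequality applies.
\end{proof}

\subsection{Changing the subgroup}
For the rest of this section we assume that {\it $G^\circ$ is a Lie group,
possibly trivial, and that $\pi|_{G^\circ}$ is norm continuous}.

\begin{definition}
A compact subgroup $U$ of $G$ is {\it transversal} if it commutes with $G^\circ$,
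$U\cap G^\circ=\{e\}$, and $G^\circ U$ is open.
\end{definition}

Such a $U$ is profinite, and $G^\circ U\cong G^\circ\times U$ topologically. Its
conjugates and its open subgroups are again transversal.

\begin{lemma}\label{lem:transversal}
Transversal subgroups exist, and the intersection of any two is open in each.
\end{lemma}

\begin{proof}
By the Gleason-Yamabe theorem \cite{mz}, $G$ has an open subgroup $O$ with
arbitrarily small compact normal subgroups $U$ for which $O/U$ is a Lie group. As
$G^\circ$ has no small subgroups, we may arrange that $U\cap G^\circ=\{e\}$. Both
subgroups are normal in $O$, so they commute. The group $O/G^\circ U$ is Lie and
totally disconnected, hence discrete. Thus $U$ is transversal.

If $U'$ is also transversal, then $U'\cap G^\circ U$ is open in $U'$. Its
projection to $G^\circ$ is a continuous homomorphism from a profinite group to a
Lie group. Hence the kernel, $U'\cap U$, is open in $U'$.
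\end{proof}

Let $K$ be a dense subgroup of $G$. For a finite subset $F$ of $K$ we put
\[
E_F(\xi)=\sum_{k\in F}\norm{k\xi-\xi}^2.
\]
The next lemma is the heart of the matter. The vector $\xi$ moves by an amount of
order $E_F(\xi)^{1/2}$, but the gauge changes only by the square of this. The use
of square roots of states as almost invariant vectors is familiar from the theory
of amenable representations \cite{bekka}.

\begin{lemma}\label{lem:index}
Let $W$ be transversal, and $V$ an open normal subgroup of $W$. There are a
finite subset $F$ of $K$ and a constant $C$ for which
\[
\Phi_W(\xi)\leq\Phi_V(\xi)+CE_F(\xi)\quad\text{for all }\xi\text{ in }\fH.
\]
\end{lemma}

\begin{proof}
Let $R(\xi)=\rho_V(\xi)^{1/2}=|X_V(\xi)^*|$. The inequality of Araki and Yamagami
\cite{ay} states that $\norm{|X|-|Y|}_2\leq\sqrt2\norm{X-Y}_2$. Thus
$\norm{R(\xi)-R(\xi')}_2\leq\sqrt2\norm{\xi-\xi'}$.

Let $\kappa$ be the representation of $G$ by conjugation on the Hilbert-Schmidt
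operators. Since $G^\circ W$ normalizes $V$, we have $R(h\xi)=\kappa(h)R(\xi)$
for $h$ in $G^\circ W$. Hence $R=R(\xi)$ is fixed by $\kappa(V)$, and
\begin{equation}\label{eq:Rmoves}
\norm{\kappa(k)R-R}_2\leq\sqrt2\norm{k\xi-\xi}\quad\text{for }k\text{ in }K\cap G^\circ W.
\end{equation}

We first control the action of $G^\circ$ on $R$. As $\kappa|_{G^\circ}$ is norm
continuous, its derivative $d\kappa$ takes values in bounded skew-adjoint
operators. The set $K\cap G^\circ V$ projects onto a dense subset of $G^\circ$.
Thus we may choose elements $k_j=\exp(Y_j)v_j$ of $K$, with $v_j$ in $V$, so that
the $Y_j$ form a basis of the Lie algebra of $G^\circ$ and
$\norm{d\kappa(Y_j)}\leq1$. Since $|\theta|\leq2|e^{i\theta}-1|$ for
$|\theta|\leq1$, the spectral theorem gives
\[
\norm{d\kappa(Y_j)R}_2\leq2\norm{\kappa(\exp Y_j)R-R}_2
=2\norm{\kappa(k_j)R-R}_2.
\]
Every $x$ in $G^\circ$ is a finite product of exponentials. Hence, by
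(\ref{eq:Rmoves}), there is a constant $C_x$, independent of $\xi$, with
\begin{equation}\label{eq:poincare}
\norm{\kappa(x)R-R}_2\leq C_x\sum_j\norm{k_j\xi-\xi}.
\end{equation}

Next, since $K$ is dense, there are representatives $w_1,\dots,w_m$ of the cosets
of $V$ in $W$, and elements $x_i$ of $G^\circ$, such that $k_i'=x_iw_i\in K$. Let
$F$ consist of the $k_j$ and the $k_i'$, and put $X_i=\kappa(w_i)R$. Then
\[
\norm{X_i-R}_2=\norm{\kappa(k_i')R-\kappa(x_i)R}_2\leq C'E_F(\xi)^{1/2}
\]
for a constant $C'$, by (\ref{eq:Rmoves}) and (\ref{eq:poincare}). Finally,
$\rho_W(\xi)=\frac1m\sum_iX_iX_i^*$, and $\Psi(X_iX_i^*)=\Phi_V(\xi)$ for each
$i$. We conclude by Lemma \ref{lem:convex} (ii), with $Y=R$.
\end{proof}

Suppose that $G/G^\circ$ is compactly generated. We let $|g|$ denote the word
length of $gG^\circ$ with respect to a fixed compact symmetric generating set
containing the identity. Whether $\int_G|g|^2\,d\mu(g)$ is finite does not depend
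on the choice of this set.

\begin{proposition}\label{prop:quadratic}
Let $G/G^\circ$ be compactly generated, and $U$ transversal. There are a finite
subset $F$ of $K$ and a constant $C$ for which
\[
\Phi_U(g\xi)\leq\Phi_U(\xi)+C|g|^2E_F(\xi)\quad\text{for all }g\text{ in }G
\text{ and }\xi\text{ in }\fH.
\]
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_U$ and $O=G^\circ U$. By (\ref{eq:mono}), $\Phi$ is
$O$-invariant. Let $D$ be the preimage in $G$ of the generating set. Since
$O/G^\circ$ is compact and open, $ODO$ is a finite union of cosets $Ox$, and each
of these meets $K$. Thus $ODO=OF_0$ for a finite subset $F_0$ of $K$, and by
induction $D^r\subseteq OF_0^r$. It therefore suffices to bound
$\Phi(h\xi)-\Phi(\xi)$ by $Cr^2E_F(\xi)$ when $h=k_1\cdots k_r$, with each $k_i$
in $F_0$.

(I) Let $k\in F_0$ and $U'=k^{-1}Uk$. By Lemma \ref{lem:transversal}, $U\cap U'$
contains an open normal subgroup $V$ of $U'$. Lemma \ref{lem:index} and
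(\ref{eq:mono}) give $\Phi_{U'}\leq\Phi_V+C_1E_F\leq\Phi_U+C_1E_F$, for suitable
$F$ and $C_1$. The same argument applies with $U$ and $U'$ exchanged. Enlarging
$F$ and $C_1$, we may suppose that $F\supseteq F_0$ and
\begin{equation}\label{eq:onestep}
|\Phi(k\xi)-\Phi(\xi)|\leq C_1E_F(\xi)\quad\text{for }k\text{ in }F_0
\text{ and }\xi\text{ in }\fH.
\end{equation}

(II) Fix $\xi$, let $\nabla$ be as in Lemma \ref{lem:taylor}, and take $\eps>0$
with $\eps^2\geq E_F(\xi)$. The implied constants below depend only on $C_1$ and
the cardinality of $F$. Let $k\in F_0$ and $\norm{\zeta}\leq\eps$. Both
$\xi+\zeta$ and $k(\xi+\zeta)$ lie within $2\eps$ of $\xi$, and
$E_F(\xi+\zeta)=O(\eps^2)$. We apply (\ref{eq:onestep}) to $\xi+\zeta$, and
expand both values of $\Phi$ about $\xi$, to obtain
\[
\re\ip{\nabla}{k(\xi+\zeta)-(\xi+\zeta)}=O(\eps^2).
\]
Take $\zeta=0$, and then subtract this case from the general one. We find that
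\begin{equation}\label{eq:gradient}
\re\ip{\nabla}{k\xi-\xi}=O(\eps^2)\quad\text{and}\quad
\norm{k^{-1}\nabla-\nabla}=O(\eps).
\end{equation}

(III) Let $h_i=k_1\cdots k_i$ and $h_0=e$, so that
$h\xi-\xi=\sum_{i=1}^rh_{i-1}(k_i\xi-\xi)$. Then $\norm{h\xi-\xi}\leq r\eps$,
and $\norm{h_{i-1}^{-1}\nabla-\nabla}=O(r\eps)$ by (\ref{eq:gradient}). Hence
\[
\re\ip{\nabla}{h\xi-\xi}=\sum_{i=1}^r\re\ip{h_{i-1}^{-1}\nabla}{k_i\xi-\xi}
=O(r^2\eps^2).
\]
Lemma \ref{lem:taylor} (i) now gives $\Phi(h\xi)-\Phi(\xi)=O(r^2\eps^2)$. Let
$\eps^2$ decrease to $E_F(\xi)$.
\end{proof}

\subsection{Vanishing of the tail}

\begin{theorem}\label{theo:core}
Suppose that $G^\circ$ is a Lie group on which $\pi$ is norm continuous, that
$G/G^\circ$ is compactly generated, and that $\int_G|g|^2\,d\mu(g)<\infty$. Then
$\pi$ is stable.
\end{theorem}

\begin{proof}
Fix a unit vector $\eta$, a transversal subgroup $U$, and $\theta>0$.

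(I) We show that the orbit of $\eta$ is uniformly almost periodic for $U$. Apply
Proposition \ref{prop:quadratic} with $K=K_\eta$, which is dense by Lemma
\ref{lem:dense}. With Lemma \ref{lem:taylor} (ii), this gives
$\Phi_U(\eta_{n+1})\leq\Phi_U(\eta_n)+b_n$, where
\[
b_n=\norm{\eta_n}^2-\norm{\eta_{n+1}}^2+CE_F(\eta_n)\int_G|g|^2\,d\mu(g).
\]
The numbers $b_n$ are non-negative and independent of $t$. They are summable
because $F\subseteq K_\eta$. Choose $N$ with $\sum_{n\geq N}b_n<\theta^2/2$, and
then choose $t$ so small that $\Phi_U(\eta_N)<\theta^2/2$. Then
$\Phi_U(\eta_n)<\theta^2$ for every $n\geq N$. By (\ref{eq:varPhi}) there are
operators $A_n$, commuting with $\pi(U)$, such that
\begin{equation}\label{eq:An}
\norm{\eta_n-A_n\eta_n}\leq\theta\quad\text{and}\quad
\norm{A_n}_2\leq M=\theta/\sqrt t\quad\text{for }n\geq N.
\end{equation}

(II) We play this against Proposition \ref{prop:tail} (ii). Fix $J\geq1$ and
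$\gamma>0$. The set $S_\eta$ is dense, by Lemma \ref{lem:dense}. Hence it
contains an element $s=xu$, with $u$ in $U$, $x$ in $G^\circ$, and
$\norm{\pi(x)-I}\leq\gamma/J$. Then $\norm{\pi(u^j)-\pi(s^j)}\leq\gamma$ for
$0\leq j<J$. Put
\[
\rho_n=\frac1J\sum_{j=0}^{J-1}\ip{\cdot}{u^j\eta_n}u^j\eta_n,\quad\text{so that}\quad
\norm{\rho_n}_2^2=\frac1{J^2}\sum_{i,j=0}^{J-1}\bigl|\ip{u^i\eta_n}{u^j\eta_n}\bigr|^2.
\]
It follows that $\lim_\fU\norm{\rho_n}_2\leq w_J+2\gamma$. Since $A_n$ commutes
with $\pi(u)$, we have $\ip{A_n\eta_n}{\eta_n}=\tr(A_n\rho_n)$. Thus
(\ref{eq:An}) gives $\norm{\eta_n}^2\leq\theta+M\norm{\rho_n}_2$ for $n\geq N$,
whence
\[
\lim_n\norm{\eta_n}^2\leq\theta+M(w_J+2\gamma).
\]
Here $M$ depends on neither $J$ nor $\gamma$. Let $J\to\infty$ and $\gamma\to0$,
and then let $\theta\to0$.
\end{proof}

\section{The identity component}\label{sec:connected}

\subsection{Normal subgroups and the adjoint action}
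We now drop the assumption of norm continuity. We shall use two known theorems.

\begin{theorem}\label{theo:jrw}
{\rm \cite{jrw}} Let $\nu$ be an adapted, strictly aperiodic probability measure
on a non-compact locally compact group $H$. Then
$\sup_{h\in H}\nu^{*j}(hQ)\to0$ as $j\to\infty$, for each compact subset $Q$ of
$H$.
\end{theorem}

\begin{theorem}\label{theo:moore}
{\rm \cite[Theo.\ 1.1]{moore}} Let $L$ be a connected Lie group with Lie algebra
$\fg$, and let $X\in\fg$. Let $\fh$ be the smallest ideal for which
$\Ad(\exp\Ree X)$ acts on $\fg/\fh$ as a relatively compact group. In a
continuous unitary representation of $L$, each vector fixed by $\exp\Ree X$ is
fixed by the analytic subgroup of $\fh$.
\end{theorem}

If $\ad X$ is nilpotent, then $[X,\fg]\subseteq\fh$, since a relatively compact
unipotent group is trivial. In that case $\Ree X+\fh$ is an ideal, whose analytic
subgroup fixes every vector fixed by $\exp\Ree X$.

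Suppose that $G^\circ$ is a Lie group, with Lie algebra $\fg$ and adjoint action
$\Ad:G\to\GL(\fg)$. For an ideal $\fb$ of $\fg$, let $P_\fb$ be the projection
onto the vectors fixed by its analytic subgroup. This is the projection attached
to a normal subgroup of $G^\circ$ in \cite[Cor.\ 3.8]{spronk}. It commutes with
$\pi(G^\circ)$, and lies in the von Neumann algebra which that group generates.
Hence these projections commute with one another, and
\begin{equation}\label{eq:lattice}
P_\fb P_{\fb'}=P_{\fb+\fb'},\qquad\pi(g)P_\fb\pi(g)^{-1}=P_{\Ad(g)\fb}\quad(g\in G).
\end{equation}

\begin{proposition}\label{prop:unbounded}
Suppose that $G^\circ$ is a Lie group, that $\Ad(G)$ is not relatively compact in
$\GL(\fg)$, and that $P_\fb=0$ for every non-zero $\Ad(G)$-invariant ideal $\fb$.
Then $\pi$ is stable.
\end{proposition}

\begin{proof}
Fix a unit vector $\eta$. Define $\delta_n\geq0$ by
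$\delta_n^2=\norm{\eta_n}^2-\lim_m\norm{\eta_m}^2$, so that $\delta_n\to0$.

(I) We show that for each $n$ there is a non-zero ideal $\fb_n$ with
\begin{equation}\label{eq:nearfixed}
\norm{\eta_n-P_{\fb_n}\eta_n}\leq4\delta_n.
\end{equation}
Let $g$ and $h$ be independent, each with law $\mu^{*j}$. By
(\ref{eq:variance}), the expectation of $\norm{g^{-1}h\eta_n-\eta_n}^2$ is at
most $2\delta_n^2$. Hence, with probability at least $1/2$, $g^{-1}h$ lies in the
symmetric set
\[
B=\{y\in G:\norm{y\eta_n-\eta_n}\leq2\delta_n\}.
\]
Apply Theorem \ref{theo:jrw} to the closure of $\Ad(G)$ in $\GL(\fg)$. It shows
that the probability that $\Ad(g^{-1}h)$ lies in a given compact set tends to $0$
as $j\to\infty$. Thus $\Ad(B)$ is not relatively compact in $\GL(\fg)$.

Since $B$ is symmetric, there are $y_i$ in $B$ and unit vectors $X_i$ in $\fg$
with $\Ad(y_i)X_i\to0$. We may suppose that $X_i\to X\neq0$. The operator
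$\ad X_i$ is conjugate to $\ad(\Ad(y_i)X_i)$, so its eigenvalues tend to $0$.
Hence $\ad X$ is nilpotent. Moreover, for real $r$,
\begin{align*}
\norm{\exp(rX_i)\eta_n-\eta_n}
&=\norm{\exp(r\Ad(y_i)X_i)y_i\eta_n-y_i\eta_n}\\
&\leq4\delta_n+\norm{\exp(r\Ad(y_i)X_i)\eta_n-\eta_n}.
\end{align*}
Thus the orbit $\exp(\Ree X)\eta_n$ lies within $4\delta_n$ of $\eta_n$. So does
the element of least norm in its closed convex hull, which is fixed by
$\exp\Ree X$. The remark after Theorem \ref{theo:moore} now provides $\fb_n$.

(II) Since $K_\eta$ is dense, we may choose $k_1,\dots,k_m$ in $K_\eta$ so that
the operators $\Ad(k_i)$ have the same linear span as $\Ad(G)$. For each $n$, the
ideal $\sum_i\Ad(k_i)\fb_n$ is then non-zero and $\Ad(G)$-invariant. By
(\ref{eq:lattice}) and our hypothesis, the product of the projections
$\pi(k_i)P_{\fb_n}\pi(k_i)^{-1}$ is $0$. Hence (\ref{eq:nearfixed}) gives
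\[
\norm{\eta_n}\leq\sum_{i=1}^m\norm{(I-P_{\fb_n})k_i^{-1}\eta_n}
\leq4m\delta_n+\sum_{i=1}^m\norm{k_i^{-1}\eta_n-\eta_n},
\]
which tends to $0$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{theo:main}
Let $\mu$ be an adapted, strictly aperiodic probability measure on a locally
compact group $G$. Suppose that either

{\bf (a)} $G/G^\circ$ is discrete; or

{\bf (b)} $G/G^\circ$ is compactly generated and $\int_G|g|^2\,d\mu(g)<\infty$.

\noindent Then $\pi(\mu)^n$ converges strongly to $P_\pi$ for every continuous
unitary representation $\pi$ of $G$.
\end{theorem}

\begin{proof}
As before, we assume that $P_\pi=0$ and show that $\pi$ is stable. The hypotheses
pass to $G/N$ whenever $N$ is a closed normal subgroup of $G$ contained in
$G^\circ$.

(I) {\it Suppose that $G^\circ$ is a Lie group and $\Ad(G)$ is relatively
compact.} Choose an $\Ad(G)$-invariant inner product on $\fg$. For small $r$, let
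$\nu_r$ be the image under $\exp$ of normalized Lebesgue measure on the ball of
radius $r$. (If $G^\circ$ is trivial, let $\nu_r$ be the unit mass at $e$.) This
measure is symmetric, invariant under conjugation by $G$, and absolutely
continuous on $G^\circ$. Hence $\pi(\nu_r)$ is self-adjoint and commutes with
$\pi(G)$, and $x\mapsto\pi(x)\pi(\nu_r)$ is norm continuous on $G^\circ$.

Let $\fH_r$ be the spectral subspace of $\pi(\nu_r)$ for $[1/2,1]$. It is
$G$-invariant and $\pi(\nu_r)$ is invertible on it, so $G^\circ$ acts on it norm
continuously. Thus $\fH_r$ is stable: by Corollary \ref{cor:normcont} in case
(a), where $G^\circ$ is open, and by Theorem \ref{theo:core} in case (b). Since
$\pi(\nu_r)\to I$ strongly as $r\to0$, the spaces $\fH_r$ span a dense subspace.

(II) {\it Suppose that $G^\circ$ is a Lie group.} We use induction on its
dimension. By (I), which includes dimension $0$, we may suppose that $\Ad(G)$ is
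not relatively compact. Let $\fb$ be a non-zero $\Ad(G)$-invariant ideal, and $N$
the closure of its analytic subgroup. Then $P_\fb\fH$ carries a representation of
$G/N$, whose identity component has smaller dimension. Hence $P_\fb\fH$ is
stable. The closed span of all these spaces is therefore stable, and its
orthogonal complement is stable by Proposition \ref{prop:unbounded}.

(III) {\it The general case.} The connected group $G^\circ$ has a largest compact
normal subgroup $C$, and $G^\circ/C$ is a Lie group \cite{iwasawa,mz}. The
subgroup $C$ is normal in $G$, so $G$ acts on the unitary dual $\widehat C$.
Characters of irreducible representations are orthonormal in $L^2(C)$, and vary
continuously under conjugation. Hence the stabilizers are open, and $G^\circ$
acts trivially. For $\sigma$ in $\widehat C$, let $Q_\sigma$ be the isotypic
projection of $\pi|_C$. Then $\pi(g)Q_\sigma\pi(g)^{-1}=Q_{g\sigma}$. Thus $\fH$
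is the direct sum of the $G$-invariant subspaces
$\fH_\Omega=\bigoplus_{\sigma\in\Omega}Q_\sigma\fH$, over the orbits $\Omega$.

If $\Omega$ is finite, then $N=\bigcap_{\sigma\in\Omega}\ker\sigma$ is normal in
$G$ and acts trivially on $\fH_\Omega$. Also $C/N$ is a Lie group, and hence so
is $G^\circ/N$. Thus $\fH_\Omega$ is stable by (II).

If $\Omega$ is infinite, let $\lambda$ be the permutation representation on
$\ell^2(\Omega)$. It has no non-zero invariant vectors and factors through
$G/G^\circ$, so it is stable by (I). For $\xi$ in $\fH_\Omega$, define $[\xi]$ in
$\ell^2(\Omega)$ by $[\xi](\sigma)=\norm{Q_\sigma\xi}$. It has the same norm as
$\xi$, and
\[
[T\xi](\sigma)\leq\int_G\norm{Q_{g^{-1}\sigma}\xi}\,d\mu(g)
=\bigl(\lambda(\mu)[\xi]\bigr)(\sigma).
\]
Iterating, we get $\norm{T^n\xi}\leq\norm{\lambda(\mu)^n[\xi]}\to0$.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\mu$ be an adapted probability measure on a locally compact group $G$.
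Suppose that $G$ is a Lie group, or that $G$ is almost connected, or that $\mu$
has compact support. Then {\rm (\ref{eq:strong})} holds for all continuous
unitary representations if and only if $\mu$ is strictly aperiodic.
\end{corollary}

\begin{proof}
Necessity was noted in the introduction. Lie groups satisfy (a), and almost
connected groups satisfy (b). If $\supp\mu$ is compact, then together with a
compact neighbourhood of $e$ it generates an open dense subgroup, which must be
$G$. Thus (b) holds.
\end{proof}

\begin{remark}
Let $G$ and $\mu$ be as in Theorem \ref{theo:main}, and let $G$ act ergodically
and measure preservingly on a probability space $(X,m)$, with continuous Koopman
representation. Then
\[
\int_Gf(g^{-1}\,\cdot\,)\,d\mu^{*n}(g)\longrightarrow\int_Xf\,dm
\]
in the norm of $L^p(m)$, for $f$ in $L^p(m)$ and $1\leq p<\infty$. For bounded
$f$ this follows from the case $p=2$, and the general case follows by density.
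\end{remark}

\section{A divergent random walk}\label{sec:counter}

We now show that some hypothesis is needed in Theorem \ref{theo:main}. The
representation below is a sum of cyclic shifts of increasing length. Rare, small
rotations pass a vector from each cycle to the next, with almost no loss of norm.
This gradual exchange is modelled on a technique of Berg \cite{berg} for weighted
shifts.

\begin{theorem}\label{theo:counter}
There are a second countable, totally disconnected, locally compact group $G$, a
probability measure $\mu$ with $\supp\mu=G$, a continuous unitary representation
$\pi$, and a unit vector $\eta$, such that
\[
\norm{\pi(\mu)^n\eta-\pi(\mu)^m\eta}\geq\tfrac12\quad\text{whenever }n>m\geq1.
\]
In particular, $\mu$ is adapted and strictly aperiodic, and
{\rm (\ref{eq:strong})} fails.
\end{theorem}

\begin{proof}
(I) {\it The parameters.} For $j\geq1$, let
\[
p_j=2^{-j-1},\qquad L_j=40\cdot4^j,\qquad\alpha_j=\frac{\pi}{2L_j}.
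\]
As $\alpha_j\leq p_j$, there is $\beta_j$ in $[0,\pi/2]$ with
$p_j\sin\beta_j=(1-p_j)\sin\alpha_j$. Put $\theta_j=\alpha_j+\beta_j$ and
$z_j=1-p_j+p_je^{i\theta_j}$. Then $z_j=r_je^{i\alpha_j}$, where
\[
1\geq r_j=(1-p_j)\cos\alpha_j+p_j\cos\beta_j
\geq1-\tfrac12\alpha_j^2-p_j\sin^2\beta_j\geq1-\frac{2\alpha_j^2}{p_j}.
\]
Hence $r_j^{L_j}\geq1-\pi^2/(2L_jp_j)\geq1-2^{-j-2}$, and so
\begin{equation}\label{eq:zj}
z_j^{L_j}=i\,r_j^{L_j}\quad\text{and}\quad\prod_jr_j^{L_j}\geq\tfrac34.
\end{equation}

(II) {\it The group.} Let $t_1=0$, $t_{j+1}=t_j+L_j$, and $N_j=t_{j+1}+1$. Let
$\fH_j$ be the real Hilbert space $\ell^2(\Zee/N_j\Zee)$, with standard basis
$(e^j_n)_n$, and let $\fH=\bigoplus_j\fH_j$. The compact group
$U=\prod_j\Zee/N_j\Zee$ acts on $\fH$, its $j$th factor acting on $\fH_j$ by
translation. The element $u=(1,1,\dots)$ satisfies $ue^j_n=e^j_{n+1}$ for all $j$
and $n$.

For $t_j<n\leq t_{j+1}$, let $\Pi_n$ be the plane spanned by $e^j_n$ and
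$e^{j+1}_n$. We identify it with $\Cee$ by $ae^j_n+be^{j+1}_n\mapsto a+ib$. By the
choice of the $N_j$, the planes $\Pi_n$, for $n\geq1$, are mutually orthogonal.
Let $k_j$ be the orthogonal operator which multiplies by $e^{i\theta_j}$ on each
$\Pi_n$ with $t_j<n\leq t_{j+1}$, and which fixes the orthogonal complement of
these planes.

Let $\Gamma$ be the group generated by the $U$-conjugates of all the $k_j$, with
the discrete topology. Each $k_j$ has finitely many such conjugates, so $\Gamma$
is countable. Each element of $\Gamma$ is the identity on all but finitely many
$\fH_j$, so it commutes with an open subgroup of $U$. Hence $G=\Gamma\rtimes U$
is a second countable, totally disconnected, locally compact group, in which $U$
is open. It acts continuously on $\fH$, and we let $\pi$ be the complexification
of this action.

The subgroup $\Gamma\rtimes\bigoplus_j\Zee/N_j\Zee$ is countable and dense. We
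enumerate it as $h_1,h_2,\dots$, and choose $m_l\geq1$ so that $h_l$ is the
identity on $\bigoplus_{j>m_l}\fH_j$. Let $q_l=2^{-l}/(8t_{m_l+1})$, and
\[
\mu=\sum_jp_j\delta_{k_ju}+\sum_lq_l\delta_{h_lu}
+\Bigl(1-\sum_jp_j-\sum_lq_l\Bigr)\delta_u.
\]
This is a probability measure with support $G$.

(III) {\it The orbit.} Let $\eta=e^1_0$. We have
\[
T=\pi(\mu)=T_0+\sum_lq_l(h_l-I)u,\quad\text{where}\quad
T_0=\Bigl(I+\sum_jp_j(k_j-I)\Bigr)u.
\]
Let $t_j\leq n<t_{j+1}$. Then $u$ carries $ae^j_n+be^{j+1}_n$ to the element
$a+ib$ of $\Pi_{n+1}$. Among the rotations, only $k_j$ moves this plane, so
\[
T_0(ae^j_n+be^{j+1}_n)=a'e^j_{n+1}+b'e^{j+1}_{n+1},\quad\text{where }
a'+ib'=z_j(a+ib).
\]
By (\ref{eq:zj}), $T_0^{L_j}$ thus carries $e^j_{t_j}$ to
$r_j^{L_j}e^{j+1}_{t_{j+1}}$. It follows by induction that for each $n\geq1$ the
vector $T_0^n\eta$ lies in $\Pi_n$ and has norm at least $3/4$. Furthermore, it
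lies in $\bigoplus_{j>m}\fH_j$ as soon as $n\geq t_{m+1}$.

In particular, $(h_l-I)uT_0^n\eta=0$ for $n\geq t_{m_l+1}$. Since $T$ and $T_0$
are contractions, telescoping gives
\[
\norm{T^n\eta-T_0^n\eta}\leq\sum_{i=0}^\infty\norm{(T-T_0)T_0^i\eta}
\leq\sum_l2q_lt_{m_l+1}=\tfrac14.
\]
For $n>m\geq1$ the vectors $T_0^n\eta$ and $T_0^m\eta$ are orthogonal. Hence
$\norm{T^n\eta-T^m\eta}\geq\frac34\sqrt2-\frac12>\frac12$.
\end{proof}

\begin{remark}
The failure also occurs for ergodic actions. The powers of $T$ converge on each
finite dimensional subrepresentation, by Corollary \ref{cor:normcont}. Hence they
diverge on the orthogonal complement, in the real space $\fH$, of all such
subrepresentations. The Gaussian action built on this complement is ergodic, and
its Koopman representation contains the complement; see \cite[A.1, A.7]{bhv}.
\end{remark}

The group of Theorem \ref{theo:counter} is not compactly generated, and our
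results leave the following case undecided.

\begin{question}
If $G/G^\circ$ is compactly generated, can the moment condition in Theorem
\ref{theo:main} be weakened, or removed?
\end{question}

\end{document}
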